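# STEFAN'S MELTING AND FREEZING PROBLEM FROM NEWTONIAN DYNAMICS WITH CONSERVATIVE NOISE

Claude

*Autonomous unpublished manuscript*

We consider anharmonic lattices in dimension $d\ge2$ which evolve by Newton's equations, perturbed by an arbitrarily weak energy conserving noise acting only on the velocities. Under a mixing condition at almost every temperature, the diffusively rescaled energy profile converges to the solution of a Stefan problem. Its melting temperature and latent heat are those of the Hamiltonian, and its conductivity is given by the Green–Kubo formula. We verify the condition in every dimension for an explicit model with positive latent heat.

**1. Introduction.** A body which conducts heat, melts and freezes is described macroscopically as follows. Its temperature $\theta=\Theta(\rho)$ is a nondecreasing function of its energy density $\rho$. This function equals the melting temperature $T_c$ on an interval $[\rho_-,\rho_+]$, whose length is the latent heat. Each phase obeys Fourier's law, and the boundary between the phases moves so as to conserve energy:

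$$
\begin{aligned}
&\partial_t\rho=\operatorname{div}(\kappa(\theta)\nabla\theta)&&\text{in each phase},\\
&\theta=T_c,\quad(\rho_+-\rho_-)\,\mathsf v=(\kappa\partial_n\theta)_--(\kappa\partial_n\theta)_+&&\text{on the boundary}.
\end{aligned}\tag{1.1}
$$

Here $n$ points into the hot phase and $\mathsf v$ is the normal velocity. The problem is to derive (1.1), together with $\Theta$ and $\kappa$, from the motion of the molecules.

Chayes and Swindle [11] and Landim and Valle [16] obtained one-dimensional Stefan problems from exclusion processes with moving boundaries; see [8, 12] for later models. In these systems the free boundary is built into the jump rules. Rezakhanlou [20] and Bertini, Buttà and Rüdiger [7] treated phase transitions of spin systems, under a purely stochastic dynamics at fixed temperature.

For Hamiltonian lattices with conservative noise, even a single phase is difficult. The heat equation has been derived for harmonic chains [3, 15]. For anharmonic chains, Bernardin and Olla [6] proved convergence of the Green–Kubo formula. Olla and Sasada [18] obtained the equilibrium fluctuations with a noise which also acts on the positions, and left the nonlinear equation open. The obstacles are reviewed in [4].

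In our model each site carries a rotor, and the rotors interact through a smooth potential of finite range. Pairs of velocities are also rotated at random, as in [5]. The dynamics makes no reference to phases, to a temperature or to an interface. We show that the energy follows (1.1) in the weak sense, for all times and without regularity assumptions on the free boundary. To our knowledge this is the first derivation of Stefan's problem from a Hamiltonian dynamics with conservative noise. The noise may be arbitrarily weak, but it cannot be removed. Its rates decay as a stretched exponential of the distance, and our proof does not cover a noise of strictly finite range.

There are three technical difficulties. First, the noise does not move the positions, so no sector condition is available. We prove a hypocoercive estimate, in the spirit of [24] and uniform in the volume: the entropy production controls the Fisher information in all directions tangent to the energy surface. This estimate also controls large energies.

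Second, the system is nongradient, and we need Varadhan's characterization of closed forms [22]. Its proof for Gibbs measures in [23] assumes mixing up to the boundary under all boundary conditions. We prove it under a condition which concerns only the bulk.

Third, there is no mixing at the melting temperature. We deal with this temperature through the global entropy balance.

**2. Main results.** Fix $d\ge2$. Let $\mathbb S=\mathbb R/2\pi\mathbb Z$, let $\mathbb T^d$ be the unit torus and $\mathbb T_N^d$ the discrete torus. We write $|x|$ for the sup norm (the torus distance on $\mathbb T_N^d$), $\Lambda_L=\{|x|\le L\}$, and $\tau_x$ for the translations.

Configurations are $\omega=(q,p)\in(\mathbb S\times\mathbb R)^{\mathbb T_N^d}$. Let $V\ge0$ be a smooth function of $(q_x)_{|x|\le r_0/2}$, invariant under the lattice symmetries which fix the origin. Put

$$V_x=\tau_xV,\qquad U=\sum_xV_x,\qquad e_x=\tfrac12p_x^2+V_x,\qquad H=\sum_xe_x,$$

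and $\partial_x=\partial/\partial q_x$, $U_x=\partial_xU$, $U_{xy}=\partial_x\partial_yU$. Fix any $\gamma,\ell>0$ and set $\gamma_z=\gamma e^{-\sqrt{|z|/\ell}}$. The generator is $\mathcal L=A+S$, where

$$A=\sum_x(p_x\partial_x-U_x\partial_{p_x}),\qquad S=\sum_{\{x,y\}}\gamma_{x-y}P_{xy}^2,\qquad P_{xy}=p_x\partial_{p_y}-p_y\partial_{p_x}.$$

It conserves $H$ and the Gibbs measures $\mu_T^N\propto e^{-H/T}d\omega$. We always write $\beta=1/T$.

*Thermodynamics.* Define

$$\mathfrak p(\beta)=\lim_NN^{-d}\log\int e^{-\beta H}d\omega,\qquad \mathfrak s(\rho)=\inf_{\beta>0}\{\beta\rho+\mathfrak p(\beta)\},\qquad\Theta=1/\mathfrak s'.$$

The function $\Theta$ is defined above the ground state energy $\rho_*$, and we extend it by $2(\rho-\rho_*)$ below. Because of the kinetic energy, it is Lipschitz, nondecreasing and equal to $2\rho+O(1)$. The mean energy of a translation invariant Gibbs measure on $\mathbb Z^d$ at temperature $T$ belongs to $\Theta^{-1}(T)$. The flat pieces of $\Theta$ are the first-order transitions.

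*Regular temperatures.* A finite family $v=(v_y)$ is *admissible* if $v_y=\partial_y\phi_y$ for smooth local functions $\phi_y$ of $q$. In the *even case*, where $V$ is even in each variable, we also require each $\phi_y$ to be even in each variable. For a measure $\nu$ let

$$\mathcal Q_\nu(v)=\sum_{|x-y|\le R}\nu\big((\partial_xv_y)^2\big)+\beta\sum_{x,y}\nu(U_{xy}v_xv_y).$$

We call $T$ *regular* if there is a unique Gibbs measure $\mu_T$ on $\mathbb Z^d$ and, for some $R$ and $c>0$,

$$\mathcal Q_{\mu_T}(v)\ge c\sum_y\mu_T(v_y^2)\qquad\text{for all admissible }v.\tag{2.1}$$

This is a local form of strict positivity of the Helffer–Sjöstrand operator [14]. For every $V$, all large $T$ are regular. Indeed, uniqueness is Dobrushin's theorem, and Wirtinger's inequality gives $\mu_T((\partial_yv_y)^2)\ge e^{-C\beta}\mu_T(v_y^2)$.

*The conductivity.* Let $W_i=\sum_{|x|\le r_0}x_iV_x$. The Hamiltonian energy current is $j_i=p_0\partial_0W_i$. With $\mathcal J=\sum_x\tau_xj_1$ and $\kappa_0=\frac12\sum_z\gamma_zz_1^2$, set

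$$\kappa(T)=\kappa_0+\lim_{N\to\infty,\ \lambda\downarrow0}\frac1{T^2N^d}\int_0^\infty e^{-\lambda t}\mu_T^N\big(\mathcal J\,e^{t\mathcal L}\mathcal J\big)\,dt.\tag{2.2}$$

We shall see that the joint limit exists at regular temperatures, and that $\kappa_0\le\kappa(T)\le\kappa_0+C/T$.

*The Stefan problem.* Let $I\subset(0,\infty)$ be a compact interval in which almost every temperature is regular, and let $\Phi$ be a primitive of $\kappa$ on $I$. Fix a measurable $\rho_0$ with $\Theta(\rho_0)\in I$. The enthalpy form of (1.1) is

$$\partial_t\rho=\Delta\Phi(\Theta(\rho)),\qquad\rho(0,\cdot)=\rho_0.\tag{2.3}$$

A *weak solution* is a distributional solution on $\mathbb R_+\times\mathbb T^d$, weakly continuous in time, with $\Theta(\rho)\in I$. There is at most one, because two solutions satisfy

$$\frac12\frac d{dt}\|\rho-\rho'\|_{H^{-1}}^2=-\int(\rho-\rho')\{\Phi(\Theta(\rho))-\Phi(\Theta(\rho'))\}\,du\le0.\tag{2.4}$$

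*The initial states.* Let $\pi^N=N^{-d}\sum_xe_x\delta_{x/N}$. We assume that the initial laws have smooth positive densities $f^N$ such that:

(H1) $\pi^N$ converges in probability to $\rho_0(u)\,du$.

(H2) $N^{-d}\int f^N\log f^Nd\omega\to-\int\mathfrak s(\rho_0)\,du$.

(H3) $\sum_x\int\{p_x^4+(\partial_x\log f^N)^4+(\partial_{p_x}\log f^N)^4\}f^Nd\omega\le CN^d$.

Recall that, for Riemann integrable $b$ bounded away from zero,

$$N^{-d}\log\int e^{-\sum_xb(x/N)e_x}d\omega\to\int\mathfrak p(b(u))\,du.\tag{2.5}$$

Hence the local Gibbs states $f^N\propto\exp\{-\sum_xe_x/T_0(x/N)\}$ satisfy (H1)–(H3) whenever $T_0:\mathbb T^d\to I$ is Riemann integrable and $\Theta^{-1}(T_0(u))$ is a single point $\rho_0(u)$ for almost every $u$.

*The hydrodynamic behavior.* Let $\pi_t^N$ be the empirical energy of the process with generator $N^2\mathcal L$.

THEOREM 2.1. *Assume that almost every temperature in $I$ is regular and that* (H1)–(H3) *hold. Then, for every $t\ge0$, $\pi_t^N$ converges in probability to $\rho(t,u)\,du$, where $\rho$ is the unique weak solution of* (2.3).

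THEOREM 2.2. *For every $d\ge2$ there are $J,h>0$ and a smooth function $s:\mathbb S\to[-1,1]$ such that, for the nearest-neighbor potential*

$$U=-J\sum_{x\sim y}s(q_x)s(q_y)-h\sum_xs(q_x)+\mathrm{const},\tag{2.6}$$

*every $T\ne1$ is regular and $\Theta^{-1}(1)=[\rho_-,\rho_+]$ has positive length.*

*Consequently, start this system from the local Gibbs state of any Riemann integrable temperature profile which is bounded away from zero and almost everywhere different from $1$. For all $\gamma,\ell>0$, its energy profile converges to the weak solution of the two-phase Stefan problem* (1.1), *with $T_c=1$ and $\kappa$ given by* (2.2).

**3. The linearized problem.** This section describes the correction of order $1/N$ to local equilibrium. Besides $P_{xy}$, consider the vector fields

$$M_{xy}=p_x\partial_y-U_y\partial_{p_x},\qquad Q_{xy}=U_x\partial_y-U_y\partial_x.$$

All of them are divergence free and annihilate $H$, and $A=\sum_yM_{yy}$. The letter $Z$ stands for a field $P_{xy}$ or $M_{xy}$. Let $\mathcal C$ be the space of smooth local functions whose derivatives grow at most polynomially. Fix a translation invariant Gibbs measure $\mu$ at temperature $T$, and write $\|\cdot\|$ for the norm of $L^2(\mu)$.

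A *closed form* is a translation covariant family $\Omega=(\Omega_Z)=(\Omega^P_{xy},\Omega^M_{xy})$ in $L^2(\mu)$ with two properties. First, for finite families $g_Z\in\mathcal C$,

$$\sum_ZZg_Z=0\quad\Longrightarrow\quad\sum_Z\mu(\Omega_Zg_Z)=0.\tag{3.1}$$

Second, $\|\Omega\|_*^2=\mathcal E(\Omega,\Omega)+\|\Omega_{00}^M\|^2$ is finite, where

$$\mathcal E(\Omega,\Omega')=\tfrac12\sum_z\gamma_z\,\mu(\Omega_{0z}^P\Omega'^P_{0z}).$$

The *exact forms* $dg=(Z\sum_x\tau_xg)$, $g\in\mathcal C$, are closed. So are the forms $X^i=(Z\sum_xx_ie_x)$, whose $P_{0z}$ and $M_{00}$ components are $z_ip_0p_z$ and $j_i$.

Closed forms have local potentials. Take finite sets $\Lambda\subset\Lambda'$ with $|\Lambda'|\geq2$. Let $U_\Lambda$ be the sum of the $V_x$ which depend on $q_\Lambda$, and let $K=\frac12|p_{\Lambda'}|^2$, with the Euclidean norm. A *shell* is obtained by fixing $q$ outside $\Lambda$, $p$ outside $\Lambda'$, and a value $E>\max U_\Lambda$ of $K+U_\Lambda$. It is a compact connected manifold, whose tangent spaces are spanned by the fields $Z$ that move only $q_\Lambda$ and $p_{\Lambda'}$.

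Given smooth compactly supported $g_Z$, solve the elliptic equation $\sum Z^2u=\sum Zg_Z$ on each shell and apply (3.1) to $g_Z-Zu$. This shows that $\Omega$ is orthogonal to all divergence free families. Hence, on almost every shell, $\Omega_Z=Z\varphi$ for some $\varphi\in H^1$.

In particular, $\delta_\sigma=\varphi\circ\sigma-\varphi$ is well defined for every orthogonal transformation $\sigma$ of finitely many momenta. By the Poincaré inequality on circles,

$$\|\delta_\sigma\|\le2\|\Omega_{xy}^P\|\quad\text{if $\sigma$ acts only on }(p_x,p_y).\tag{3.2}$$

Let $\Omega_y^{\rm odd}=-\frac12\delta_\sigma$ for the reflection $\sigma:p_y\mapsto-p_y$. If $g\in\mathcal C$ is even in $p_y$, then $M_{yy}g$ is odd in $p_y$, and so equals $P_{yz}g'$ for some $g'\in\mathcal C$. By (3.1),

$$\mu(\Omega^M_{yy}\,g)=\mu(\Omega^P_{yz}\,g')=-\mu(\Omega_y^{\rm odd}M_{yy}g).\tag{3.3}$$

Following the sector estimate of [18], define

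$$\mathcal B(\Omega,\Omega')=\mathcal E(\Omega,\Omega')+\mu\big(\Omega_{00}^M\Omega_0'^{\,\rm odd}-\Omega_0^{\rm odd}\Omega'^M_{00}\big).$$

By (3.2), $\mathcal B$ is continuous for $\|\cdot\|_*$. Clearly $\mathcal B(\Omega,\Omega)=\mathcal E(\Omega,\Omega)$. By (3.3),

$$\mathcal B(\Omega,dg)=\sum_{y\in\operatorname{supp}g}\mu(\Omega_{yy}^Mg)+\sum_{\{x,y\}}\gamma_{x-y}\,\mu(\Omega_{xy}^PP_{xy}g).\tag{3.4}$$

We call $\Omega$ *harmonic* if (3.4) vanishes for all $g\in\mathcal C$. The *current* of $\Omega$ is

$$J_i(\Omega)=-\mathcal B(\Omega,X^i)=-\tfrac12\sum_z\gamma_zz_i\,\mu(p_0p_z\Omega_{0z}^P)-\mu(W_i\Omega_{00}^M).\tag{3.5}$$

Since $(X^i)_0^{\rm odd}=0$, (3.2) gives, at every temperature,

$$\mathcal E(\Omega,\Omega)=0\quad\Longrightarrow\quad J(\Omega)=0.\tag{3.6}$$

PROPOSITION 3.1. *Let $T$ be regular. For every closed form $\Omega$ there is $\xi\in\mathbb R^d$ such that $\Omega-\xi\cdot X$ is a limit of exact forms for $\|\cdot\|_*$.*

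This is proved in Section 6. We call $\xi$ the *slope*. Since $P_{0z}(p_0p_z)=p_0^2-p_z^2$, the $P_{0z}$ component of an exact form is orthogonal to $p_0p_z$. Therefore

$$\mu(p_0p_z\Omega_{0z}^P)=T^2\,\xi\cdot z.\tag{3.7}$$

PROPOSITION 3.2. *Let $T$ be regular. The limit* (2.2) *exists, and every harmonic form of slope $\xi$ satisfies*

$$J(\Omega)=-T^2\kappa(T)\xi,\qquad\mathcal E(\Omega,\Omega)=T^2\kappa(T)\,\xi\cdot\xi.$$

PROOF. By Proposition 3.1, $\mathcal E(\Omega,\Omega)=\mathcal B(\Omega,\xi\cdot X)=-\xi\cdot J(\Omega)$. By (3.6), a harmonic form of slope zero has no current. So the current of a harmonic form is a linear function of its slope, and this function commutes with the lattice symmetries.

By Lemma 5.3 below, every limit point of the expression in (2.2) equals $-T^{-2}J_1(\Omega)$ for a harmonic form of slope $(1,0,\dots,0)$. Hence the limit exists. By symmetry, the linear function is multiplication by $-T^2\kappa(T)$. □

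**4. Proof of Theorem 2.1.** Let $f_t$ be the density at time $t$ and $E_t$ the corresponding expectation. In Section 5 we prove

$$\int_0^\infty N^{2-d}\sum_{x,y}\gamma_{x-y}E_t\big[(P_{xy}\log f_t)^2+(M_{xy}\log f_t)^2\big]dt\le C,\tag{4.1}$$

$$\int_0^\infty e^{-t}N^{-d}\sum_xE_t[p_x^4]\,dt\le C.\tag{4.2}$$

Fix $t_0>0$. Sample $t\in[0,t_0]$ and $x\in\mathbb T_N^d$ uniformly, and then a configuration with density $f_t$. Let $\mathbb Q_N$ be the law of $(t,u,\pi,\omega)$, where $u=x/N$, $\pi$ is the empirical energy and $\omega$ is the configuration seen from $x$. Let $\Omega_Z^N=NZ\log f_t$, also seen from $x$.

Along a subsequence, $\mathbb Q_N\to\mathbb Q$ and $\Omega_Z^N\mathbb Q_N\to\Omega_Z\mathbb Q$ weakly. By (4.1), $\Omega_Z\in L^2(\mathbb Q)$. The $L^2$ norms are lower semicontinuous, also after restriction to a time interval. By (4.2), $p_0^2$ is uniformly integrable.

A *test function* $F(t,u,\pi)$ is a smooth compactly supported function of $t$, $u$ and finitely many Fourier coefficients of $\pi$. Since $ZH=0$, for $Z=P_{xy}$ or $M_{xy}$,

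$$|ZF|\le CN^{-d-1}(1+|x-y|)(1+p_x^2+p_y^2).\tag{4.3}$$

If $G_x$ is the value of $G=\delta F/\delta\pi$ at the point corresponding to the site $x$, then

$$M_{yy}F=N^{-d}\sum_{|x-y|\le r_0}(G_x-G_y)M_{yy}V_x.\tag{4.4}$$

The first lemma plays the role of the one- and two-block estimates of [13].

LEMMA 4.1. *Under $\mathbb Q$, the measure $\pi$ has a density $\rho$, with $\mathbb Q[\rho(u)^2]<\infty$. Given $(t,u,\pi)$, the law $\mu$ of $\omega$ is a translation invariant Gibbs measure at temperature $\theta(u)=\Theta(\rho(u))>0$.*

PROOF. In this proof only, adjoin to $\pi$ the measure $N^{-d}\sum_x\cos(p_x)\delta_{x/N}$. In the limit the two measures have densities $\rho(u)=\mu(e_0)$ and $c(u)=\mu(\cos p_0)$. The bound on $\rho$ follows from (4.2).

The measure $\mu$ is translation invariant. By (4.1), $\mu(Zg)=0$ for smooth local $g$ with bounded derivatives. So $\mu$ is invariant under rotations of finitely many momenta. By Schoenberg's theorem, given $q$ and the spatial average $T(\omega)$ of the $p_x^2$, the momenta are independent centered Gaussians of variance $T(\omega)$.

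The entropy of $f_t$ relative to a product of uniform and Gaussian laws is $O(N^d)$. Hence the law of $p_0$ under $\mathbb Q$ is absolutely continuous, and $T(\omega)>0$. Testing $M_{yy}$ on $p_ya(q)$ times a function of distant momenta gives $\mu(T\partial_ya-U_ya\mid T)=0$. Thus $\mu(\cdot\mid T)$ is Gibbs at temperature $T$.

For neighbors $y,z\ne0$, we have $\cos p_y-\cos p_z=P_{yz}g$ with $g=g(p_y,p_z)$ bounded. By (4.1), $\mathbb Q_N[\cos p_0(\cos p_y-\cos p_z)]=O(1/N)$. Sum along paths which avoid the origin, average over $|y|\le\varepsilon N$, and let $N\to\infty$ and then $\varepsilon\to0$. This gives $\mathbb Q[c(u)^2]=\mathbb Q[e^{-T(\omega)}]$.

Since $c(u)=\mu(e^{-T(\omega)/2})$, the variable $T(\omega)$ is constant under $\mu$. Its value must be $\Theta(\mu(e_0))=\Theta(\rho(u))$. This value does not involve the adjoined measure, which we may now average out. □

LEMMA 4.2. *For almost every $(t,u,\pi)$, $\Omega$ is a harmonic closed form for $\mu$. Moreover $\theta\in W^{1,1}(\mathbb T^d)$ and*

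$$z\cdot\nabla\theta(u)=\mu(p_0p_z\Omega_{0z}^P).\tag{4.5}$$

PROOF. Translation covariance is clear. In (3.1) and (3.4) it suffices to consider a countable dense set of compactly supported functions; for (3.1) one cuts off by a function of $K+U_\Lambda$. Property (3.1) then follows by integration by parts and (4.3).

If $F$ vanishes near $t=0$ and $t=t_0$, then

$$N\,\mathbb Q_N[\mathcal L(Fg)]=-N^{-1}\mathbb Q_N[g\,\partial_tF]\to0.$$

Integrate by parts once in each term of $S$, and in the terms $M_{yy}$ with $y\in\operatorname{supp}g$. By (4.1)–(4.3), the terms in which $P_{xy}$ falls on $F$ add up to $O(1/N)$. For $y\notin\operatorname{supp}g$, use (4.4) and move $M_{yy}$ off $V_x$ by parts. Then (4.1) gives $N\mathbb Q_N[gM_{yy}F]=O(N^{-d-1})$. What remains converges to $-\mathbb Q[F\,\mathcal B(\Omega,dg)]$, so $\Omega$ is harmonic.

Finally, let $g_n(p)\uparrow p^2$ be smooth, even, bounded and nonnegative. Write $g_n(p_0)-g_n(p_z)=P_{0z}\psi_n$, with $\psi_n$ of mean zero on circles. Then $\psi_n$ is bounded, $|\psi_n|\le C(p_0^2+p_z^2)$ and $\psi_n\to p_0p_z$. A summation by parts in space gives, in the limit $N\to\infty$,

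$$\mathbb Q[g_n(p_0)\,z\cdot\nabla_uF]=-\mathbb Q[F\psi_n\Omega^P_{0z}].$$

Letting $n\to\infty$ proves (4.5). □

PROOF OF THEOREM 2.1. By (3.5) and (4.5), the current $J=J(t,u,\pi)$ of $\Omega$ is

$$J=-\kappa_0\nabla\theta+J^A,\qquad J_i^A=-\mu(W_i\Omega_{00}^M)\in L^2(\mathbb Q).$$

For a test function $F=F(\pi)$, the expectation of $N^2SF$ is that of $\kappa_0N^{-d}\sum_xp_x^2\,\Delta G(x/N)$, up to an error whose time integral vanishes by (4.2). For $N^2AF$ we use (4.4) and integrate by parts. It follows that, for every $t\le t_0$, the law of $\pi_t^N$ converges to a law $\mathbb P_t$ satisfying

$$\mathbb P_t[F]-F(\rho_0)=\int_0^t\mathbb P_r\Big[\int\nabla G\cdot J(r,u,\pi)\,du\Big]dr.$$

We apply the superposition principle [1, Theorem 7.1]. It states that a weakly continuous probability solution of a continuity equation on $\mathbb R^\infty$, with integrable velocity components, is the family of marginals of a measure on integral curves. With Fourier coefficients as coordinates, we obtain a random weakly continuous path $\rho_t$ with marginals $\mathbb P_t$, which solves

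$$\partial_t\rho=-\operatorname{div}J=\kappa_0\Delta\Theta(\rho)-\operatorname{div}J^A.\tag{4.6}$$

We write $\mathbb E$ for its expectation. Almost surely $\rho$ and $J^A$ are square integrable.

For given $J^A$, (4.6) is a gradient flow in $H^{-1}$ with square integrable forcing and finite initial energy. By [9, Theorem 3.6] it has a solution with $\Theta(\rho)\in L^2(0,t_0;H^1)$. As in (2.4), this is its only square integrable solution. Hence $\nabla\theta$ and $J$ are square integrable along almost every path.

We now compare two entropy balances. The microscopic one is

$$\int f_0\log f_0-\int f_t\log f_t=N^2\int_0^t\sum_{\{x,y\}}\gamma_{x-y}E_r[(P_{xy}\log f_r)^2]\,dr.\tag{4.7}$$

For continuous positive $b_1,\dots,b_m$, the entropy inequality and (2.5) give

$$-N^{-d}\int f_t\log f_t\le E_t\Big[\min_i\Big\{\langle\pi^N,b_i\rangle+\int\mathfrak p(b_i)\Big\}\Big]+o(1).$$

Let $N\to\infty$ and then let the $b_i$ exhaust a dense set. By (H2) and lower semicontinuity, for almost every $t$,

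$$\mathbb E\int_0^t\!\!\int\mathcal E(\Omega,\Omega)\le\mathbb E\int\mathfrak s(\rho_t)-\int\mathfrak s(\rho_0).\tag{4.8}$$

For the macroscopic balance let $\mathfrak s_I(\rho)=\inf_{1/\beta\in I}\{\beta\rho+\mathfrak p(\beta)\}$. Then $\mathfrak s_I\ge\mathfrak s$, with equality exactly where $\Theta\in I$. Also $b:=\mathfrak s_I'(\rho)=1/\theta_I$, where $\theta_I$ is the point of $I$ closest to $\theta$. By concavity and (4.6),

$$\int\mathfrak s_I(\rho_{r+\varepsilon})-\int\mathfrak s_I(\rho_r)\le\int_r^{r+\varepsilon}\!\!\int\nabla b_r\cdot J_{r'}\,du\,dr'.$$

Integrate over $r\in[0,t]$, divide by $\varepsilon$ and let $\varepsilon\to0$. Since $\int\mathfrak s_I$ is weakly upper semicontinuous, for almost every $t$,

$$\int\mathfrak s_I(\rho_t)-\int\mathfrak s(\rho_0)\le\int_0^t\!\!\int\nabla b\cdot J.\tag{4.9}$$

Let $\mathcal R$ be the space-time set where $\theta$ is a regular interior point of $I$. The gradient of a Sobolev function vanishes almost everywhere on the preimage of a null set. So $\nabla\theta_I=0$ almost everywhere outside $\mathcal R$. On $\mathcal R$, (3.7) and (4.5) show that the slope is $\nabla\theta/\theta^2$, and Proposition 3.2 gives

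$$J=-\kappa(\theta)\nabla\theta,\qquad\nabla b\cdot J=\mathcal E(\Omega,\Omega).$$

Thus (4.8) and (4.9) imply

$$\mathbb E\int_0^t\!\!\int\mathbf 1_{\mathcal R^c}\,\mathcal E(\Omega,\Omega)+\mathbb E\int(\mathfrak s_I-\mathfrak s)(\rho_t)\le0.$$

Both terms vanish. The second gives $\theta\in I$. The first, with (3.6), gives $J=0$ outside $\mathcal R$. Therefore $J=-\nabla\Phi(\theta)$ almost everywhere, and $\rho$ is the weak solution of (2.3). The limit is deterministic and independent of the subsequence, which proves the theorem. □

**5. Hypocoercivity.** The computations below are justified by inserting a compactly supported function of $H$, which commutes with all the operators, and letting it increase to $1$.

PROPOSITION 5.1. *Estimate* (4.1) *holds.*

PROOF. By conservation of energy, $\int f_t\log f_t\ge-CN^d$. So (4.7) bounds the terms with $P_{xy}$, and we must control the others by them. In this proof time is not speeded up.

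*Commutators.* Direct computation gives

$$[P_{xy},A]=M_{xy}-M_{yx},\qquad[M_{xy},A]=Q_{xy}-\sum_zU_{yz}P_{xz},$$

$$[Q_{xy},A]=\sum_z(U_{yz}M_{zx}-U_{xz}M_{zy}).$$

For a pair $b=\{u,v\}$, let $D_b$ be the matrix with entry $1$ at $(v,u)$, entry $-1$ at $(u,v)$, and zeros elsewhere. The commutator with $P_b=P_{uv}$ acts on the triple of matrices $(P,M,Q)$ by

$$R_b(P,M,Q)=(D_bP-PD_b,\ D_bM,\ 0).$$

Hence $F=(P_{xy}f,M_{xy}f,Q_{xy}f)_{x,y}$ solves the closed system

$$\partial_tF=\sum_b\gamma_b(P_b-R_b)^2F-AF+\mathcal KF,\tag{5.1}$$

where $-\mathcal K$ is the linear map given by the commutators with $A$.

Let $\Psi$ be a nonnegative quadratic form with constant coefficients, and put $Y=F/f$. After integration by parts, the contribution of $b$ to $\frac d{dt}\int f\Psi(Y)$ is

$$2\gamma_b\int f\,\{-\Psi(P_bY-R_bY)+\Psi(R_bY)+\Psi(Y,R_b^2Y)\}.$$

The transport terms with $A$ cancel. Therefore

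$$\frac d{dt}\int f\Psi(Y)\le2\int f\{\mathcal N_\Psi(Y)+\Psi(Y,\mathcal KY)\},\tag{5.2}$$

where $\mathcal N_\Psi(Y)=\sum_b\gamma_b\{\Psi(R_bY)+\Psi(Y,R_b^2Y)\}$. The rest is linear algebra. We write $Y=(P,M,Q)$ and $M=\Sigma+B$, with $\Sigma$ symmetric and $B$ antisymmetric.

*Weights.* Let $\bar\gamma=\sum_{z\ne0}\gamma_z$. For $x\ne y$ let $\alpha_{xy}=\gamma_{x-y}/\bar\gamma\le1/8$ and $g_{xy}=\min(1,\mathsf A\alpha_{xy})$, and put $g_{xx}=2$. We claim that for large $\mathsf A$, independent of $N$,

$$\tfrac12\sum_{v\ne x,y}\alpha_{xv}g_{vy}+2\alpha_{xy}\le\tfrac34g_{xy}\qquad(x\ne y).\tag{5.3}$$

This is clear if $g_{xy}=1$. Otherwise $|x-y|\to\infty$ as $\mathsf A\to\infty$, and we split the sum at a distance $r$. The terms with $|v-x|\le r$ give at most $(1+o(1))g_{xy}$. Those with $|v-y|\le r$ give at most $C_rg_{xy}/\mathsf A$. The others give at most $\varepsilon_rg_{xy}$, with $\varepsilon_r\to0$, because $\sqrt a+\sqrt b\ge\sqrt{a+b}+\frac12\sqrt{\min(a,b)}$. Choosing $r$ and then $\mathsf A$ proves (5.3).

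Put $|M|^2=\sum g_{xy}M_{xy}^2$, and similarly for the other matrices. Note that $g_{xy}$ is comparable to $\gamma_{x-y}$. By (5.3), $\sum_b\gamma_b|R_bY|^2\le C|Y|^2$. The maps $\sum_b\gamma_bR_b^2$ and $\mathcal K$ are bounded in this norm.

*The symmetric part.* Take $\Psi=|\Sigma|^2$ and suppose first that $M$ is symmetric. Then

$$\Psi(R_bY)=\tfrac12\sum_{y\notin b}(g_{vy}M_{uy}^2+g_{uy}M_{vy}^2)+4M_{uv}^2+\tfrac12g_{uv}(M_{uu}-M_{vv})^2,$$

while $\sum_b\gamma_b\Psi(Y,R_b^2Y)=-\bar\gamma|M|^2$. By (5.3), $\mathcal N_\Psi\le-\frac14\bar\gamma|M|^2$. For general $M$, boundedness gives

$$\mathcal N_{|\Sigma|^2}\le-\tfrac18\bar\gamma|\Sigma|^2+C|B|^2.\tag{5.4}$$

*The remaining parts.* Along $\dot Y=\mathcal KY$ we have

$$\dot P=-2B,\qquad\dot B=-Q+O(|P|),\qquad\dot\Sigma=O(|P|),\qquad\dot Q=O(|M|).$$

It is essential that $Q$, being antisymmetric, does not appear in $\dot\Sigma$.

The form $\psi(a,b,c)=2a^2+2ab+b^2+bc+c^2$ is positive definite. Its derivative along $(-2b,-c,0)$ is at most $Ca^2-\frac14(b^2+c^2)$. For $\varepsilon,\tau\in(0,1)$ set

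$$\Psi(Y)=|\Sigma|^2+\varepsilon\sum_{x,y}g_{xy}\,\psi(P_{xy}/\tau,\ B_{xy},\ \tau Q_{xy}).$$

With $C$ independent of $\varepsilon$ and $\tau$, the quantity $2\mathcal N_\Psi+2\Psi(Y,\mathcal KY)$ is at most

$$-\Big(\frac{\bar\gamma}8-C\varepsilon\Big)|\Sigma|^2-\Big(\frac\varepsilon{4\tau}-C\Big)\big(|B|^2+\tau^2|Q|^2\big)+C_\tau|P|^2.$$

Choose $\varepsilon$ small and then $\tau$ small. Then $\Psi$ is comparable to $|Y|^2$, and

$$\frac d{dt}\int f\Psi(Y)\le-c\int f|Y|^2+C\int f|P|^2.\tag{5.5}$$

By (H3), $\int f\Psi(Y)\le CN^d$ at time zero. Integrating (5.5) and using (4.7) proves (4.1). □

LEMMA 5.2. *Estimate* (4.2) *holds.*

PROOF. We use a modified $H^{-1}$ norm. Let $k_x=p_x^2/2$ and $\Delta_\gamma h(x)=2\sum_y\gamma_{x-y}(h(y)-h(x))$, so that $Se_x=\Delta_\gamma k_x$. Let $h$ solve

$$h(0)=0,\qquad-\Delta_\gamma h(z)+4\gamma_zh(z)=N^{-d}\quad(z\ne0).$$

By the maximum principle $h\ge0$. Summing the equations gives $3\Delta_\gamma h(0)=1-N^{-d}$. Thus $\Delta_\gamma h=\nu-N^{-d}$, where $\nu$ is a symmetric probability with $\nu(0)\ge1/3$ and $\nu(z)=4\gamma_zh(z)$ for $z\neq0$.

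Let $\mathsf G$ be $-h$ plus the constant which makes its mean zero. Put $G=\mathsf G*e$ and $\Xi=\sum_xG_xe_x$. Since $e_x\ge k_x\ge0$,

$$
\begin{aligned}
S\Xi&=-2\sum_{x,y}\big(\nu(x-y)-N^{-d}\big)e_xk_y+2\sum_{x\ne y}\nu(x-y)k_xk_y\\
&\le-\tfrac23\sum_xk_x^2+2N^{-d}H^2.
\end{aligned}
$$

The Fourier symbol $D(\zeta)$ of $-\Delta_\gamma$ is at least $c|\zeta|^2$, and that of $\mathsf G$ is $\hat\nu/D$ for $\zeta\ne0$. It follows that $h(z)\le C|z|^2$, hence $1-\hat\nu\le CD$, and hence $\hat\nu^2/D\le\hat\nu/D+C$. Therefore

$$\sum_{|x-y|\le r_0}(G_x-G_y)^2\le C\Big(\Xi+C\sum_xe_x^2\Big).$$

Now $A\Xi=2\sum_{|x-y|\le r_0}(G_x-G_y)M_{yy}V_x$, and $M_{yy}(G_x-G_y)=O(|p_y|)$ in this sum. Move $M_{yy}$ off $V_x$ by parts and apply Young's inequality. With $\xi(t)=N^{-d-2}E_t\Xi$, we get for large $N$

$$\xi'-\xi+\tfrac12N^{-d}\sum_xE_tk_x^2\le C+CN^{2-d}\sum_yE_t(M_{yy}\log f_t)^2.$$

Here we used $E_tH^2=E_0H^2\le CN^{2d}$. Moreover $\xi(0)\le C$, and $\xi$ is bounded in time for fixed $N$. Multiply by $e^{-t}$, integrate over $[0,\infty)$ and use (4.1). □

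LEMMA 5.3. *The expression in* (2.2), *before the limit is taken, lies in $[\kappa_0,\kappa_0+C/T]$. If $T$ is regular, each of its limit points equals $-T^{-2}J_1(\Omega)$ for a harmonic form of slope $(1,0,\dots,0)$.*

PROOF. We work in $L^2(\mu_T^N)$. Let $\partial_tu_t=(S-A-\lambda)u_t-\mathcal J$ with $u_0=0$, and let $u=\lim_{t\to\infty}u_t$. The function $u$ is translation invariant with mean zero, and the expression in (2.2) is $\kappa_0-T^{-2}\mu_T^N(uj_1)$.

Put $\mathcal D(u)=\sum_b\gamma_b\|P_bu\|^2$. Since $j_1=P_{0z}(p_z\partial_0W_1)$,

$$\tfrac12\partial_t\|u_t\|^2+\lambda\|u_t\|^2+\mathcal D(u_t)=-\mu^N_T(\mathcal Ju_t)\le C\{TN^d\mathcal D(u_t)\}^{1/2}.$$

Averaging over long times gives the stated bounds, and also $\lambda\|u\|^2\le CN^d$.

The derivatives $F$ of $u_t$ solve (5.1), with a damping term and a source of squared norm $O(N^d)$. The computation leading to (5.5) applies in the same way to $\mu_T^N(\Psi(F))$. Averaging in time again, we obtain $\sum_z\gamma_z(\|P_{0z}u\|^2+\|M_{0z}u\|^2)\le C$.

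Since $\mu_T^N\to\mu_T$, the family $(Zu)$ converges weakly along a subsequence to a closed form $\Omega'$. By (3.7) and translation invariance, its slope is zero. For $g\in\mathcal C$,

$$\mu_T^N(u\,\mathcal Lg)=\lambda\mu_T^N(ug)+\mu_T^N(\mathcal Jg).$$

The left side tends to $-\mathcal B(\Omega',dg)$, and the last term to $\mathcal B(X^1,dg)$. By the Poincaré inequality noted after Lemma 6.1, $\sum_x\tau_xg$ has variance $O(N^d)$. So the middle term is $O(\sqrt\lambda)$, and $\Omega=X^1+\Omega'$ is harmonic. Finally, $\mu_T^N(uj_1)\to-\mu_T(W_1\Omega'^M_{00})=J_1(\Omega)+\kappa_0T^2$. □

**6. Closed forms.** In this section we prove Proposition 3.1. The temperature is regular and $\mu=\mu_T$. For a family $v$ we write $|v|^2=\sum_yv_y^2$.

We start with a localization formula. Choose $\zeta$ supported in $\Lambda_r$, with $\sum\zeta^2=1$ and $\sum_a(\zeta(x-a)-\zeta(y-a))^2\le C|x-y|^2r^{-2}$. Put $v_y^a=\zeta(y-a)v_y$. Expanding the products gives

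$$\Big|\mathcal Q_\nu(v)-\sum_a\mathcal Q_\nu(v^a)\Big|\le Cr^{-2}\nu(|v|^2),\tag{6.1}$$

with $C$ independent of $\nu$ and $R$.

LEMMA 6.1. *There are $c,\eta,R_1>0$ with the following property. Let $\Lambda$ be a cube with fixed exterior configuration, or a large torus. Let $\nu\propto e^{-\mathcal H}dq_\Lambda$, where $|\partial_x\mathcal H-\beta U_x|\le\eta$ for all $x\in\Lambda$. Then $\mathcal Q_\nu(v)\ge c\,\nu(|v|^2)$ for every admissible family of functions of $q_\Lambda$ which vanishes within distance $R_1$ of $\Lambda^c$.*

PROOF. Fix $r$ large in (6.1). The form $\mathcal Q(v^a)$ only contains derivatives in the cube $D=a+\Lambda_{r+R}$. We may multiply $v^a$ in (2.1) by functions of the variables outside $D$. By continuity, (2.1) then holds for $v^a$ under the Gibbs measure in $D$ with any boundary condition.

The conditional law of $\nu$ in $D$ has density $e^{O(\eta|D|)}$ with respect to this measure. The form $\mathcal Q$ is the sum of a nonnegative term and a bounded one, so the inequality persists for small $\eta$. Sum over $a$. □

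Let $\mathsf L=\sum_x(\partial_x^2-\partial_x\mathcal H\,\partial_x)$ and $\mathcal A=-\mathsf L+\operatorname{Hess}\mathcal H$, so that $\nabla(-\mathsf L\varphi)=\mathcal A\nabla\varphi$. In the even case the measures $\nu$ we use are even in each variable. If $\varphi^{\rm ev}$ is the symmetrization of $\varphi$, the one-site Poincaré inequality then gives

$$\nu\big((\varphi-\varphi^{\rm ev})^2\big)\le C\nu(|\nabla\varphi|^2).\tag{6.2}$$

Apply Lemma 6.1 to gradients of eigenfunctions of $\mathsf L$, using (6.2) in the even case. This shows that $\mu_T^N$ satisfies a Poincaré inequality uniformly in $N$.

The next lemma identifies the slope as the coefficient of a collision invariant.

LEMMA 6.2. *For every closed form $\Omega$ there is $\xi$ such that the increments of $\Omega-\xi\cdot X$ satisfy $\|\delta_\sigma\|=o(|x-y|)$, uniformly over orthogonal transformations $\sigma$ of $(p_x,p_y)$.*

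PROOF. Let $\sigma_{xy}$ exchange $p_x$ and $p_y$, and let $\mathbf e$ be a coordinate vector. Carry the value $p_0$ to the site $n\mathbf e$ by successive exchanges. The increment is a Birkhoff sum of $\delta_{\sigma_{0\mathbf e}}$ for the measure preserving map $\tau_{\mathbf e}\sigma_{0\mathbf e}$.

This map fixes $p_0$, acts as a Bernoulli shift on the other momenta, and is mixing on $q$ because $\mu$ is unique. Its invariant functions are therefore the functions of $p_0$. By the mean ergodic theorem, the increment is $nF_{\mathbf e}(p_0)+o(n)$ in $L^2$, where $F_{\mathbf e}=\mu(\delta_{\sigma_{0\mathbf e}}\mid p_0)=-F_{-\mathbf e}$. Let $F$ be the vector of these $d$ functions.

Let $\sigma(p_0,p_y)=(p_0',p_y')$. To realize $\sigma$, carry $p_0$ to a neighbor of $y$ along at most $d$ segments, act there, and carry it back. We may also carry $p_y$ instead. With (3.2), this gives

$$\delta_\sigma=y\cdot\{F(p_0)-F(p_0')\}+o(|y|)=-y\cdot\{F(p_y)-F(p_y')\}+o(|y|).$$

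Hence $F(a)+F(b)$ is invariant under rotations of $(a,b)$. Expanding in Hermite polynomials gives $F(a)=\xi a^2/2+\mathrm{const}$. The main term above is then exactly the increment of $\xi\cdot X$. □

We now replace $\Omega$ by $\Omega-\xi\cdot X$. The next step constructs a square integrable potential in a large cube. Slow modes attached to the boundary may exist, and we discard them.

LEMMA 6.3. *There is an integer $m\ge3$ such that, for all large $L$, there are $\phi\in L^2(\mu)$, an indicator function $\chi$ with $\mu(\chi)\to1$, and functions $r_y$, with the following properties.*

(i) *$\|\phi\|^2=o(L^{d+2})$, and $\|\phi\circ\sigma_{xy}-\phi\|=o(L)$ uniformly in $x,y\in\Lambda_{mL}$.*

(ii) *$P_{xy}\phi=\chi\Omega_{xy}^P$ for $x,y\in\Lambda_{mL}$.*

(iii) *$M_{xy}\phi=\chi\Omega_{xy}^M-p_xr_y$ for $x\in\Lambda_{mL}$ and $y\in\Lambda_L$. The numbers $\varepsilon_y=\max_x\|p_xr_y\|$ satisfy $\sum_{|y|\le L/2}\varepsilon_y=o(L^d)$.*

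PROOF. Consider the shells with $\Lambda=\Lambda_L$ and $\Lambda'=\Lambda_{mL}$, and put $n=|\Lambda'|$. Let $\chi$ be the indicator of $\{|2E/n-T|\le\eta'\}$, with $\eta'$ small. Since $U_\Lambda/n\le Cm^{-d}$, we have $\mu(\chi)\to1$ if $m$ is large. We work on the shells where $\chi=1$.

Let $\varphi$ be the potential of $\Omega$. Write $\langle\cdot\rangle$ for the average over the sphere $|p_{\Lambda'}|^2=2K$, and put $\bar\varphi=\langle\varphi\rangle$ and $\varphi_1=\varphi-\bar\varphi$. The spectral gap of Kac's walk [10] bounds the variance on the sphere by $C/n$ times the sum, over all pairs, of the mean variances under rotations of that pair. By Lemma 6.2,

$$\|\varphi_1\|^2=o(L^{d+2}).\tag{6.3}$$

On a shell, $\bar\varphi$ is a function of $q_\Lambda$. Let $b_y$ be its partial derivatives. Take a set $B\subset\Lambda'$ of five sites near $y$. The derivative along the shell is

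$$\partial_y-U_y\frac{p_{\Lambda'}\cdot\partial_p}{|p_{\Lambda'}|^2}=\sum_{x\in B}\frac{p_x}{|p_B|^2}M_{xy}+U_y\Big(\frac{p_B\cdot\partial_p}{|p_B|^2}-\frac{p_{\Lambda'}\cdot\partial_p}{|p_{\Lambda'}|^2}\Big).$$

The last field is tangent to the spheres, and has divergence $3|p_B|^{-2}-(n-2)|p_{\Lambda'}|^{-2}$. Thus

$$b_y=\Big\langle\sum_{x\in B}p_x|p_B|^{-2}\Omega_{xy}^M\Big\rangle-3U_y\big\langle\varphi_1|p_B|^{-2}\big\rangle.$$

Since $|B|=5$, $\langle|p_B|^{-4}\rangle$ is bounded. So the first term is $O(1)$ in $L^2$. In the second, Lemma 6.2 allows us to replace $B$ by any of $\lfloor n/5\rfloor$ disjoint sets $B_i$ of five sites, at a cost $o(L)$. On the sphere the variables $|p_{B_i}|^{-2}$ are negatively correlated, so their average has variance $O(1/n)$. By (6.3),

$$\max_y\|\chi b_y\|=o(L).\tag{6.4}$$

The law of $q_\Lambda$ on a shell is $\nu\propto(E-U_\Lambda)^{n/2-1}dq_\Lambda=e^{-\mathcal H}dq_\Lambda$. With $\hat\beta=(n/2-1)/K$, which is uniformly close to $\beta$,

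$$\partial_y\mathcal H=\hat\beta U_y,\qquad\partial_y\partial_z\mathcal H=\hat\beta U_{yz}+O(1/n).$$

Let $c$ be the constant of Lemma 6.1. Let $\Pi$ project onto the eigenfunctions of $-\mathsf L$ with eigenvalue in $(0,c/4]$, restricted to even functions in the even case. Set

$$\phi=\chi\,\{\varphi-\nu(\bar\varphi)-\Pi\bar\varphi\},\qquad r=\chi\,\nabla\Pi\bar\varphi.$$

Then (i), (ii) and the identity in (iii) follow from Lemma 6.2 and (6.2)–(6.4).

It remains to estimate $r$, which we do by an Agmon-type argument. Let $\mathcal V$ be the space of gradients of functions in the range of $\Pi$. It is finite dimensional, $\mathcal A$ maps it to itself with norm at most $c/4$, and $r$ is the orthogonal projection of $b$ on $\mathcal V$. Let

$$w_y=\min\big(e^{\epsilon\operatorname{dist}(y,\Lambda^c)},\sqrt L\big),$$

and let $\tilde w$ be $w$ set to zero within distance $R_1$ of $\Lambda^c$. Then $\sum w_y^2\le CL^{d+1}$ and $\sum w_y^{-2}\le C_\epsilon L^{d-1}$.

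For $v\in\mathcal V$, the $O(1/n)$ terms of the Hessian contribute to $\nu(\tilde w^2v\cdot\mathcal Av)$ at most

$$\frac Cn\,\nu\Big(\sum_yw_y^2|v_y|\sum_z|v_z|\Big)\le C_\epsilon m^{-d}\nu(|wv|^2).$$

The other terms are at least $\mathcal Q_\nu(\tilde wv)-C(\epsilon+\eta')\nu(|wv|^2)-C\nu(|v|^2)$. Choose $\epsilon$ and $\eta'$ small, and then $m$ large. Lemma 6.1 gives

$$\tfrac c2\,\nu(|wv|^2)-C\nu(|v|^2)\le\nu(\tilde w^2v\cdot\mathcal Av).$$

Let $\mathsf M$ be the norm of $v\mapsto wv$ on $\mathcal V$. The right side is at most $\frac c4\mathsf M^2\nu(|v|^2)$, so $\mathsf M\le C$. Using this bound and its adjoint, we get $\nu(|wr|^2)\le C\nu(|b/w|^2)$. Since $w_y^2=L$ on $\Lambda_{L/2}$, (6.4) gives $\sum_{|y|\le L/2}\|r_y\|^2=o(L^d)$. Finally, $r_y$ is constant on spheres, so $\varepsilon_y\le C\|r_y\|$. □

PROOF OF PROPOSITION 3.1. As in [22], we cut $\phi$ off and average over translations. For a set $D$ of sites, let $\mathsf E_D$ be the conditional expectation given $q_{\Lambda_L}$ and $p_D$.

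*Cutting off the momenta.* For disjoint $D,B\subset\Lambda_{2L}$ with $|B|\le6$, we claim that

$$\|\mathsf E_{D\cup B}\phi-\mathsf E_D\phi\|=o(L).\tag{6.5}$$

Take $cL^d$ disjoint sets $B_i\subset\Lambda_{3L}\setminus\Lambda_{2L}$ of the same size as $B$. The corresponding increments are orthogonal, so one of them has norm at most $CL^{-d/2}\|\phi\|=o(L)$. By Lemma 6.3(i), exchanging $B$ with $B_i$ costs $o(L)$. This proves (6.5).

Let $L/8\le k\le L/4$ and $\psi=\mathsf E_{\Lambda_k}\phi$. Let $B\subset\Lambda_{2L}\setminus\Lambda_k$ consist of five consecutive sites, and put $\zeta_B=\beta-3|p_B|^{-2}$. This function is square integrable with mean zero. For $y\in\Lambda_{L/2}$ and $x\in\Lambda_k$, Gaussian integration by parts gives

$$\partial_y\psi=\mathsf E_{\Lambda_k}\Big[\sum_{z\in B}\frac{p_z}{|p_B|^2}M_{zy}\phi+U_y\zeta_B\phi\Big],\qquad\partial_{p_x}\psi=\mathsf E_{\Lambda_k}\Big[\sum_{z\in B}\frac{p_z}{|p_B|^2}P_{zx}\phi+p_x\zeta_B\phi\Big].$$

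The first formula, with $B$ near $y$, and (6.5) yield

$$\|\partial_y\psi\|\le o(L)+C\varepsilon_y\qquad(k<|y|\le k+r_0).\tag{6.6}$$

In the last term of the second formula we may replace $\phi$ by $u=\mathsf E_{\Lambda_k\cup B}\phi-\mathsf E_{\Lambda_k\setminus\{x\}}\phi$, which has norm $o(L)$. By the Schwarz inequality, this term has norm at most $C\|p_xu/|p_B|\|$. Hardy's inequality on the five-dimensional spheres of $(p_x,p_B)$ bounds this by $C\|u\|+C\sum_{z,z'\in B\cup\{x\}}\|P_{zz'}u\|$. Thus

$$\|\partial_{p_x}\psi\|\le o(L)+C\sum_{z\in B}\|\Omega_{xz}^P\|.\tag{6.7}$$

*Cutting off the positions.* Put $c_y=2^{|y|-k}$ for $k+r_0<|y|\le L$, and $c_y=0$ otherwise. Let $\mathcal D_k(g)=\sum_yc_y\|\partial_yg\|^2$, and let $\mathsf L_k$ be the generator of this form for the marginal of $\mu$ on $q_{\Lambda_L}$. The function $g=(1-\mathsf L_k)^{-1}\psi$ maximizes

$$2\mu(\phi g)-\|g\|^2-\mathcal D_k(g)$$

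among functions of $(q_{\Lambda_L},p_{\Lambda_k})$. The maximum $a_k$ lies in $[0,\|\phi\|^2]$. Since $\mathcal D_{k+1}\le\frac12\mathcal D_k$, we have $a_{k+1}\ge a_k+\frac12\mathcal D_k(g)$. We can therefore choose $k$ so that $\mathcal D_k(g)\le C\|\phi\|^2/L=o(L^{d+1})$. By the Schwarz inequality, $\sum_{|y|>k+r_0}\|\partial_yg\|=o(L^d)$.

For $k<|y|\le k+r_0$ we have $\partial_yg=(1-\mathsf L_k)^{-1}(\partial_y\psi-\beta\sum_zc_zU_{yz}\partial_zg)$. Together with (6.6), this gives

$$\sum_{y\notin\Lambda_k}\|M_{yy}g\|=\sqrt T\sum_{y\notin\Lambda_k}\|\partial_yg\|=o(L^d).\tag{6.8}$$

*Averaging.* We claim that $|\Lambda_k|^{-1}dg\to\Omega$ for $\|\cdot\|_*$. For $x,y\in\Lambda_k$, the fields $\partial_{p_x}$, $P_{xy}$ and $M_{yy}$ commute with $(1-\mathsf L_k)^{-1}\mathsf E_{\Lambda_k}$. This operator is a contraction which fixes the functions of $\omega_{\Lambda_k}$.

Let $Z$ be $M_{00}$ or $P_{0z}$, and approximate $\Omega_Z$ by bounded local functions. Lemma 6.3 shows that the translates of $Z$ inside $\Lambda_k$ contribute $\Omega_Z+o(1)$. For $P_{0z}$ this contribution has norm at most $\|\Omega_{0z}^P\|$, so we may sum over $z$ by dominated convergence. The other translates of $M_{00}$ are negligible by (6.8).

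There remain the translates $P_{xy}$ of $P_{0z}$ with $x\in\Lambda_k$ and $y\notin\Lambda_k$. There are at most $C\min(|z|,L)L^{d-1}$ of them, and $\|P_{xy}g\|\le C\|\partial_{p_x}\psi\|$. If $|z|\le L$, use (6.7) with $y\in B$. The contribution then has norm at most

$$C\frac{|z|}L\Big(o(L)+\sum_{|z'-z|\le5}\|\Omega_{0z'}^P\|\Big).$$

If $|z|>L$, choose $B$ within distance $L/3$ of $x$. Since $\|\Omega^P_{0z'}\|\le C\gamma_{z'}^{-1/2}$, the norm is at most $Ce^{\sqrt{L/\ell}/3}$. In both cases the sum of the squares against $\gamma_z$ tends to zero. This proves the claim.

Finally, $g$ depends on finitely many variables. By a radial cutoff in the momenta and Friedrichs' mollification lemma, $dg$ is a limit of exact forms. □

**7. A model with latent heat.** We prove Theorem 2.2. Fix $\delta$ small, then $J$ large, and then $h$ large, all depending only on $d$.

Let $\tilde s:\mathbb S\to[-1,1]$ be smooth, even and nondecreasing on $[0,\pi]$, with $\tilde s(\pi-\vartheta)=-\tilde s(\vartheta)$. Suppose that it vanishes only at $\pm\pi/2$, and that $|\tilde s|=1$ outside a fraction $\delta$ of the circle. Define $s(q)=\tilde s(\vartheta)$, where $q=c\int_0^\vartheta e^{-h\tilde s}$ and $c$ makes this map a diffeomorphism of $\mathbb S$.

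The potential (2.6) belongs to the even case. With $s_x=s(q_x)$, its Gibbs weight is

$$\exp\Big\{K\sum_{x\sim y}s_xs_y+b\sum_xs_x\Big\}\prod_xd\vartheta_x,\qquad K=\beta J,\quad b=(\beta-1)h.$$

Thus the state $s=1$ has lower energy and the state $s=-1$ has higher entropy. The system is a ferromagnet in the variables $|q_x|\in[0,\pi]$. Let $\mu_L^\pm$ be the measures in $\Lambda_L$ with boundary condition $s=\pm1$. We use the random-cluster representation, as is done for the Ising model in [19].

LEMMA 7.1. *If $T\ne1$, then $\mu_L^+(|q_0|)-\mu_L^-(|q_0|)\le Ce^{-cL}$. If $T=1$, then $\mu_L^+(s_0)\ge1/2$.*

PROOF. Let $T\neq1$. We prove the first bound for every bounded increasing function of $|\vartheta_0|$. By symmetry we may then replace $b$ by $|b|>0$.

It suffices to show that under $\mu_{4L}^-$, with probability at least $1-Ce^{-cL}$, the sites with $s=1$ separate the origin from the boundary. Indeed, explore the set $\{s<1\}$ from the boundary. On this event the conditional law near the origin has plus boundary conditions, and so dominates $\mu_{4L}^+$.

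Given the other spins, $|s_x|<1$ has probability at most $3\delta$. If $\beta\le1/2$, then $b\ge h/2$, and $s_x<1$ has conditional probability at most $4\delta$. Counting paths settles this case.

Suppose now that $\beta>1/2$, so that $K\geq J/2$. Give an open edge the weight $2\sinh(K|s_xs_y|)\mathbf 1\{s_xs_y>0\}$ and a closed edge the weight $e^{-K|s_xs_y|}$. The spin marginal is unchanged.

We first show that the boundary cluster is unlikely to reach a given site $x\in\Lambda_{2L}$. Outside an event of probability $Ce^{-cL}$, at least half of the sites of every connected set of size at least $L$ have $|s|=1$. Suppose that this holds and that $x$ is connected to the boundary.

Let $C_r$ be the open cluster of $x$ within $\Lambda_r$. Then $|C_{3L}|\ge L$ and $|C_{4L}|\le CL^d$. So, for some $3L\le r<4L$, at most $C|C_r|(\log L)/L$ open edges leave $C_r$. Close these edges and reverse the spins of $C_r$. The weight is multiplied by at least $\exp\{|C_r|(b-CK(\log L)/L)\}$.

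In the image, $C_r$ is the cluster of $x$. A preimage is determined by the edges that were closed, so there are at most $\exp\{C|C_r|(\log L)^2/L\}$ preimages. Hence the event has probability at most $Ce^{-cL}$, and we may sum over $x$.

Now condition on the boundary cluster and its spins, assuming that it avoids $\Lambda_{2L}$. In $\Lambda_{2L-1}$ the bound $3\delta$ still holds. Given the moduli $|s_x|$ and the edges, the remaining clusters have independent signs, each positive with probability at least $1/2$. Hence, given the moduli and the other edges, an edge between two sites with $|s|=1$ is closed with probability at most $2/(e^{2K}-1)$.

Call $x$ *good* if all sites of $x+\Lambda_1$ have $|s|=1$ and all edges between them are open. Any $k$ given sites of $\Lambda_{2L-2}$ are all bad with probability at most $\epsilon^k$, where $\epsilon$ is small by the choice of $\delta$ and $J$.

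Let $D$ be the union of $\Lambda_L$ and the bad components adjacent to it. With probability at least $1-Ce^{-cL}$, $D\subset\Lambda_{2L-3}$. The exterior boundary of $D$ then consists of at least $L$ good sites. The exterior boundary of a finite connected set is connected for sup norm adjacency [21], so these sites lie in one open cluster. Its sign is positive with probability at least $1-e^{-2bL}$. This proves the first assertion.

For $T=1$ and plus boundary conditions, the bound $\epsilon^k$ holds throughout the box, if exterior edges are declared open. By the Peierls argument, with probability at least $1/2$ the origin is good and connected to the boundary. The other clusters have symmetric signs, so $\mu_L^+(s_0)\ge1/2$. □

PROOF OF THEOREM 2.2. At $T=1$, the limits of $\mu_L^\pm$ are translation invariant Gibbs measures, exchanged by $s\mapsto-s$. Their energies differ by $2h\mu^+(s_0)\ge h$. So the latent heat is at least $h$.

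Let $T\ne1$. Lemma 7.1 and monotonicity give uniqueness of the Gibbs measure. To prove (2.1), consider the auxiliary diffusion $dq_x=-\beta U_x\,dt+\sqrt2\,dB_x$ on $\mathbb Z^d$, with semigroup $\mathsf P_t$. The variables $|q_x|$ form a monotone system of reflected diffusions. Let $\varrho(t)$ be the oscillation of $\mathsf P_t|q_0|$. By Lemma 7.1 and monotonicity, $\varrho(t)\downarrow0$.

Since $\operatorname{Hess}U$ is bounded, the reverse local Poincaré inequality [2, Theorem 4.7.2] gives

$$|\nabla\mathsf P_1g|\le C\operatorname{osc}g,\tag{7.1}$$

uniformly in the volume and the boundary condition.

We use the bootstrap of Martinelli and Olivieri [17]. Couple the maximal, stationary and minimal processes, so that $q^+\ge q\ge q^-$ at time $t$. Then $\varrho(2t)=E[g(q^+)-g(q^-)]$, where $g=\mathsf P_t|q_0|$.

By (7.1), replacing $q^\pm$ by $q$ inside $\Lambda_L$ costs at most $CL^d\varrho(t-1)^2$. After this replacement, compare with the dynamics in $\Lambda_L$ with $\pm$ boundary conditions. The expectation is then at most $\mu_L^+(|q_0|)-\mu_L^-(|q_0|)$. Hence

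$$\varrho(2t)\le CL^d\varrho(t-1)^2+Ce^{-cL}.$$

Taking $L\approx\varrho(t-1)^{-1/(2d)}$ gives $\varrho(2t)\le C\varrho(t-1)^{3/2}$. So $\varrho$ decays faster than any power.

Fix $r$ large. By monotone convergence there is a cube $D\supset\Lambda_r$ with the following property: for the dynamics in $D$ with any boundary condition, $\operatorname{osc}\mathsf P^D_{r-1}|q_x|\le\varrho(r-1)+r^{-d-1}$ for all $x\in\Lambda_r$. Let $\nu$ be the Gibbs measure in $D$, and let $\mathcal A$ be the associated operator of Section 6.

Restrict $\mathcal A$ to the families in which $v_y$ is odd in $q_y$ and even in the other variables, and regard these as functions on $[0,\pi]^D$. There $U_{xy}\le0$ for $x\ne y$. By Trotter's formula, $e^{-t\mathcal A}$ preserves positivity. By (7.1),

$$0\le e^{-r\mathcal A}\mathbf 1_{\Lambda_r}=\nabla\mathsf P_r^D\sum_{x\in\Lambda_r}|q_x|\le Cr^d\{\varrho(r-1)+r^{-d-1}\}\le e^{-1}.$$

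For admissible $v$ supported in $\Lambda_r$, Schur's test gives $\nu(v\cdot e^{-r\mathcal A}v)\le e^{-1}\nu(|v|^2)$. Jensen's inequality then gives $\nu(v\cdot\mathcal Av)\ge r^{-1}\nu(|v|^2)$.

Take $R=\operatorname{diam}D$, integrate over the boundary condition and apply (6.1). For all admissible $v$,

$$\mathcal Q_{\mu_T}(v)\ge(r^{-1}-Cr^{-2})\,\mu_T(|v|^2).$$

For large $r$ this is (2.1). Thus every $T\ne1$ is regular, and the last assertion follows from Theorem 2.1. □
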